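\documentclass[11pt]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\X}{\mathfrak X}
\newcommand{\En}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\title{Convergence of the ``true'' self-avoiding walk on strips to the true self-repelling motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The ``true'' self-avoiding walk is expected to move like $t^{2/3}$ in every one-dimensional geometry, and to converge to the true self-repelling motion of T\'oth and Werner. The published limit theorems rely on the Ray--Knight property of certain nearest-neighbor walks on $\Z$, which is lost already on the ladder. We prove the convergence for the continuous-time walk on an arbitrary periodic strip, for instance $\Z\times H$ with $H$ a finite connected graph, or $\Z$ with jumps of bounded length. The repulsion may have any strength and need not be linear. The initial local times follow the stationary measure, or any law absolutely continuous with respect to it. The proof shows that the graph can be cut along sparse cross-sections without changing the macroscopic motion, provided the invariant measure is reproduced with high precision.
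\end{abstract}

\maketitle

\section{Introduction}

Amit, Parisi and Peliti \cite{APP} proposed the ``true'' self-avoiding walk as a model of a walker who prefers the places it has visited least. Scaling arguments \cite{APP,PP} predict that in dimension one its displacement at time $t$ has order $t^{2/3}$, whatever the details of the model. T\'oth \cite{Toth} confirmed the exponent when the repulsion acts on the edges of $\Z$, and T\'oth and Vet\H o \cite{TV11} did so for a continuous-time walk with repulsion on the sites of $\Z$. The expected scaling limit, the \emph{true self-repelling motion}, was constructed by T\'oth and Werner \cite{TW}. Newman and Ravishankar \cite{NR} proved convergence to it for a lattice model introduced in \cite{TW}, and Kosygina and Peterson \cite{KP} for T\'oth's walk. A general theorem of this type is given in \cite{KMMP}.

The same scaling occurs for the walk with directed edges of \cite{TV08}. Mar\^ech\'e and Mountford \cite{MM} proved that after suitable large stopping times this walk moves by $n$ in time $n^{3/2}$, and has a limit at that scale. They observed that the same holds in a stationary environment, and raised the prospect of limit theorems for a much wider class of walks.

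All these results start from a \emph{Ray--Knight argument}. The walker passes from one half-line to the other through a single edge, and its steps on one side do not depend on what it did on the other. The local times at suitable stopping times then form a Markov chain in the space variable. This property is fragile. On the ladder $\Z\times\{0,1\}$, or on $\Z$ with jumps of length two, the walker may leave a half-line by one edge, alter the local times that govern its later steps, and return by another edge. Erschler, T\'oth and Werner \cite{ETW} asked whether the scaling limit is stable under changes of the microscopic rule. To our knowledge, the published estimates for one-dimensional models without the Ray--Knight property do not reach the exponent $2/3$. For Brownian polymers in the stationary regime, Tarr\`es, T\'oth and Valk\'o \cite{TTV} bound the variance between $t^{5/4}$ and $t^{3/2}$, in the sense of Laplace transforms.

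We prove the full limit theorem, in the stationary regime, on every periodic strip. Let $F$ be a set with $k<\infty$ elements, one of which is called $o$. A \emph{strip} is a connected graph $\Gamma$ on $\Z\times F$, invariant under translations of the first coordinate, in which each column $\{x\}\times F$ is connected and each edge joins equal or consecutive columns. We write $x(v)$ for the column of a vertex $v$. The graphs $\Z\times H$ are strips. So is $\Z$ with all edges of length at most $k$, if we take intervals of $k$ sites as columns.

We use the continuous-time model of \cite{TV11,HTV}. Let $w:\R\to[0,\infty)$ be continuous and set $r(u)=w(u)-w(-u)$. We assume that for some $c_w,C_w>0$ and all $u\geq u'$,
\begin{equation}\label{eq_rates}
w(u)+w(-u)\geq c_w,\qquad r(u)-r(u')\geq c_w(u-u'),\qquad w(u)\leq C_we^{C_w|u|}.
\end{equation}
This includes $w(u)=e^{\beta u}$ for every $\beta>0$. Given an initial profile $h_0:\Z\times F\to\R$, let
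\[
\ell_t(v)=\int_0^t\one_{\{X_s=v\}}\,ds,\qquad h_t(v)=h_0(v)+\ell_t(v).
\]
We call $h_t(v)$ the \emph{height} of $v$. At time $t$ the walk $X$ jumps from $v$ to each neighbor $v'$ at rate $w(h_t(v)-h_t(v'))$. Only differences of heights matter, so profiles are considered up to additive constants.

Let $R(u)=\int_0^ur$, and let $\mu$ be the Gibbs measure with formal weight
\[
\exp\Big(-\sum_{\{v,v'\}\text{ edge}}R(h(v)-h(v'))\Big),
\]
obtained as the limit of the measures with free boundary conditions. This is the stationary measure found in \cite{HTV}. Lemma \ref{lem_gibbs} shows that $\mu$ exists and that
\[
\sigma^2=\lim_{x\to\infty}\frac1x\int\big(h(x,o)-h(0,o)\big)^2\,d\mu\in(0,\infty).
\]
Let $\X$ be the stationary true self-repelling motion built from the standard Brownian web. Its definition is recalled in Section \ref{sec_conv}.

\begin{theorem}\label{thm_main}
Let $\Gamma$ be a strip and let $w$ satisfy \eqref{eq_rates}. Start the walk from any vertex, with an initial profile whose law is absolutely continuous with respect to $\mu$. When $N\to\infty$,
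\[
\big(N^{-2/3}x(X_{Nt})\big)_{t\geq0}\quad\text{converges in distribution to}\quad\big((k\sigma)^{-2/3}\,\X_t\big)_{t\geq0}
\]
for the topology of uniform convergence on compact sets.
\end{theorem}

The graph and the rates thus enter the limit only through one equilibrium quantity. For example, if $\Gamma=\Z\times H$ and $r(u)=u$, then $\sigma^2=1/k$ and the constant is $k^{-1/3}$. The assumption on the initial profile is essential to our proof. We do not treat the walk started from $h_0=0$, nor the discrete-time walk of \cite{APP}.

The proof compares $X$ with a walk that has a Ray--Knight property. Comparisons of resolvents through Dirichlet forms were used for exclusion processes by Sethuraman \cite{Seth} and by Quastel and Valk\'o \cite{QV}, and Quastel and Sarkar \cite{QS} used energy estimates to transfer a scaling limit. The new point here is that the two processes differ only in sparse windows. A pigeonhole argument, in the spirit of De Giorgi's slicing method, then makes the error small, although the modification inside each window is large. Our treatment of the modified walk follows the ideas of \cite{Toth,TV11,NR,KP}.

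Section \ref{sec_outline} is an outline. Section \ref{sec_proof} derives Theorem \ref{thm_main} from two propositions. Section \ref{sec_notation} defines the modified walk, and Section \ref{sec_poincare} proves a local Poincar\'e inequality. The first proposition is proved in Section \ref{sec_comparison}, and the second in Sections \ref{sec_lines} and \ref{sec_conv}. The appendix contains the estimates on the Gibbs measure.

\section{Outline of the proof}\label{sec_outline}

This section is informal. We work at the space scale $n$, hence at the time scale $n^{3/2}$ and the height scale $\sqrt n$.

\subsection{The cut walk}
We place \emph{windows} of $3L$ columns at mutual distance $M$, with $1\ll L\ll M\ll n$. In each window we delete the middle third and join the two sides by a single edge, called a \emph{bridge}. The potential of the bridge is chosen so that the profile outside the windows keeps its law, up to an error smaller than any power of $n$. This includes the height differences across the windows. The walk on the new graph has a Ray--Knight property at the bridges.

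\subsection{Comparison of the two walks}
Let $p$ solve an adjoint resolvent equation for the original walk, and let $u$ solve a resolvent equation for the cut walk. An integration by parts expresses the difference between the two resolvents as a sum of currents entering the windows. Such a current nearly vanishes if $p$ or $u$ is constant near the window, because both walks preserve the same measure. It is therefore bounded by the product of the local oscillations of $p$ and $u$, which are controlled by their local Dirichlet energies.

In macroscopic units the total energies are bounded. Since $p$ does not depend on the windows, we can place them where $p$ has only a fraction $L/M$ of its energy. The error is then about $(L/M)^{1/2}$.

\subsection{Convergence of the cut walk}
At an inverse local time, the heights at successive bridges form a random walk. The Poincar\'e inequality shows that a piece of graph between two bridges forgets its state after a local time $n^{o(1)}$. Hence these random walks are nearly independent while they are far apart, and they converge to coalescing Brownian motions. This determines the limit of the occupation measure. An estimate on exact coalescence gives tightness.

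\section{Proof of Theorem \ref{thm_main}}\label{sec_proof}

Set $t_n=k\sigma n^{3/2}$ and $\xi^n(t)=(x(X_{t_nt})-x(X_0))/n$. Since $t_{n+1}/t_n\to1$ and $\X$ is continuous, it is enough to prove that $\xi^n$ converges to $\X$.

For each $n$ and each choice of an \emph{offset} fixing the position of the windows, Section \ref{sec_notation} defines the cut walk $\tilde X$ and its Gibbs measure $\tilde\mu$. We define $\tilde\xi^n$ from $\tilde X$ as above. A column, or a vertex in it, is \emph{central} if it is at distance at least $L$ from the windows. The proportion of central columns tends to $1$.

Let $\rho$ be a \emph{local density}, that is, a bounded probability density with respect to $\mu$ depending on finitely many gradients. Under $\PP^\rho_v$, the walk starts at $v$ and the profile translated by $-x(v)$ has law $\rho\mu$. For central $v$, we define $\tilde\PP^\rho_v$ in the same way for the cut walk, normalizing $\rho$ with respect to $\tilde\mu$.

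\begin{proposition}\label{prop_comparison}
Fix $a>0$, $i_0\in F$, a local density $\rho$ and bounded continuous functions $\varphi_0,\dots,\varphi_m$. Let $S_i$ be the partial sums of independent exponential variables with rates $\lambda_1,\dots,\lambda_m$, independent of the walk. Let $\tau$ be the exit time from the columns $[-an,an]$, and
\[
A_n(y)=\E^\rho_{(y,i_0)}\Big[\prod_{i=1}^m\varphi_i\big(x(X_{t_nS_i})/n\big)\,;\ t_nS_m<\tau\Big].
\]
Define $\tilde A_n(y)$ similarly for the cut walk. The offsets can be chosen so that
\[
\frac1n\sum_{y\text{ central},\ |y|\leq an}\varphi_0(y/n)\big(A_n(y)-\tilde A_n(y)\big)\longrightarrow0.
\]
\end{proposition}

\begin{proposition}\label{prop_cut}
For any offsets and any central vertices $v_n$, the following holds under $\tilde\PP^\rho_{v_n}$.
\begin{enumerate}
\item[(i)] The random measure $dt\,\delta_{\tilde\xi^n(t)}(dx)$ converges in distribution to $dt\,\delta_{\X_t}(dx)$, for weak convergence on bounded time intervals.
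\item[(ii)] For all $a,t>0$, $\limsup_n\tilde\PP^\rho_{v_n}(\sup_{s\leq t}|\tilde\xi^n(s)|\geq2a)\leq\PP(\sup_{s\leq t}|\X_s|\geq a)$.
\end{enumerate}
\end{proposition}

We also use the tail estimate of Dumaz \cite[Section 3]{Dumaz}. By scaling and symmetry, it implies that the exit time $\tau_a$ of $\X$ from $(-a,a)$ satisfies $\PP(\tau_a\leq t)\leq C\exp(-ca^3/t^2)$.

\begin{proof}[Proof of Theorem \ref{thm_main}]
We begin with tightness. Apply Proposition \ref{prop_comparison} with $m=1$, $\lambda_1=1/\delta$, $\varphi_1=1$, $\rho=1$, and $\varphi_0$ a probability density supported in $[-a/2,a/2]$. Then $1-A_n(y)$ is the expectation of $e^{-\tau/(\delta t_n)}$. From a column $|y|\leq an/2$, a displacement larger than $2an$ forces an exit, and an exit requires a displacement of at least $an/2$. Translation invariance and Proposition \ref{prop_cut}(ii) give, for every vertex $v$,
\begin{equation}\label{eq_exit}
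\limsup_n\PP^1_v\Big(\sup_{s\leq\delta}|\xi^n(s)|>2a\Big)\leq e\,\E\big[e^{-\tau_{a/4}/\delta}\big]\leq C\delta^4/a^6.
\end{equation}
By Lemma \ref{lem_invariance}, the same bound holds for the oscillation of $\xi^n$ on any time interval of length $\delta$, with an extra factor $k$. Summing over $O(1/\delta)$ intervals shows that $\xi^n$ is tight with continuous limit points. This remains true under $\PP_v^\rho$.

Let $\xi$ be a limit point under $\PP^\rho_v$. Apply Proposition \ref{prop_comparison} with $\varphi_0$ compactly supported. The restriction to $\{t_nS_m<\tau\}$ has an effect which tends to $0$ when $a\to\infty$, by \eqref{eq_exit} and Proposition \ref{prop_cut}(ii). The average over $S_1,\dots,S_m$ of $\prod_i\varphi_i(y+\tilde\xi^n(S_i))$ is a continuous function of $y$ and of the measure in Proposition \ref{prop_cut}(i). Therefore
\[
\int\varphi_0(y)\,\E\prod_{i=1}^m\varphi_i(y+\xi(S_i))\,dy=\int\varphi_0(y)\,\E\prod_{i=1}^m\varphi_i(y+\X_{S_i})\,dy.
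\]
Let $\varphi_0$ tend to the Dirac mass at $0$. By uniqueness of Laplace transforms and continuity of the paths, $\xi$ and $\X$ have the same finite-dimensional marginals. Finally, any law absolutely continuous with respect to $\mu$ is a limit in total variation of laws $\rho\mu$ with $\rho$ a local density.
\end{proof}

\section{Notation and the cut walk}\label{sec_notation}

We take $n$ large and set
\[
L=\lceil(\ln n)^4\rceil,\qquad\Theta=\exp\big((\ln n)^{3/4}\big),\qquad M=\big\lfloor\exp\big((\ln n)^{4/5}\big)\big\rfloor.
\]
Every power of $L$ is $o(\Theta)$, every power of $\Theta$ is $o(M)$, and $M=n^{o(1)}$. A quantity is \emph{negligible} if it is $O(n^{-p})$ for every $p$, uniformly in the offset and in the location. We write $\epsilon_n$ for such quantities. The constants $c,C>0$ do not depend on $n$.

\subsection{The cut graph}
Given an offset $c_0\in\{0,\dots,M-1\}$, let $c_j=c_0+jM$. The $j$-th window consists of the columns $c_j,\dots,c_j+3L$. The graph $\tilde\Gamma$ is obtained by deleting the columns strictly between $c_j+L$ and $c_j+2L$, and adding a bridge between $a_j=(c_j+L,o)$ and $(c_j+2L,o)$.

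Let $\gamma>0$ be the even function given by Lemma \ref{lem_gibbs} below. Ordinary edges keep the potential $R$ and the rate function $w$. Bridges have the potential $-\ln\gamma$ and the rate function
\[
\tilde w(u)=1+\max(0,-\gamma'(u)/\gamma(u)).
\]
Thus $\tilde w(u)-\tilde w(-u)$ is again the derivative of the potential. These rates define the cut walk $\tilde X$, and these potentials define the Gibbs measure $\tilde\mu$.

The part of $\tilde\Gamma$ between $a_{j-1}$ and $a_j$, including both, is a \emph{cell}. It consists of one bridge and $M-L+1$ columns. Consecutive cells share one vertex, and each edge lies in one cell. Under $\tilde\mu$ the gradients in different cells are i.i.d., and follow the Gibbs measure of the cell with free boundary conditions.

\begin{lemma}\label{lem_gibbs}
(i) The Gibbs measures with free boundary conditions on long intervals of columns converge locally to a translation invariant measure $\mu$. Under $\mu$, and under the free measure on the columns $0,\dots,m$, the variable $h(m,o)-h(0,o)$ is centered with variance $\sigma^2m+O(1)$, where $\sigma^2>0$. Under all these measures, $\PP(|h(v)-h(v')|>u)\leq Ce^{-cu^2}$ for every edge $\{v,v'\}$.

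(ii) Let $g_L$ be the centered Gaussian density of variance $\sigma^2L$. There is an even $C^1$ function $\gamma$ with $\frac12\leq\gamma/g_L\leq2$ and $|\gamma'(u)|\leq C(1+|u|)\gamma(u)$ which has the following property. Let $I$ be an interval of at most $n^2$ columns with central endpoints. Restrict the profile to those columns of $I$ which are not strictly inside a window. The laws of this restriction under $\mu$ and $\tilde\mu$ are at negligible total variation distance.
\end{lemma}

The proof is in the appendix. We call an edge \emph{good} if its gradient is at most $(\ln n)^{2/3}$ in absolute value, or at most $L$ for a bridge. Each edge is good outside an event of negligible probability. If the gradient of a good edge is changed by at most $2$, both rates on this edge are at most $\Theta$.

\subsection{Generators}
The rest of this section applies to $\Gamma$, to $\tilde\Gamma$ and to a single cell. The symbol $\E$ denotes integration of the profile under the corresponding Gibbs measure. We write $w_{vv'}$ for the rate of the jump from $v$ to $v'$, and $\partial_v$ for the derivative in the height of $v$. For a function $f(v,h)$ we omit $h$ and set
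\[
Gf(v)=\partial_vf(v)+\sum_{v'\sim v}w_{vv'}\big(f(v')-f(v)\big),\qquad G^*f(v)=-\partial_vf(v)+\sum_{v'\sim v}w_{v'v}\big(f(v')-f(v)\big).
\]
The operator $G$ generates the walk and its profile. The operator $G^*$ generates the same process with $h$ replaced by $-h$. We apply these operators at $v$ only to bounded functions for which $f(v,\cdot)$ is absolutely continuous in $h(v)$, with integrable derivative.

Integration by parts gives $\E[\partial_v\Phi]=\E[\Phi\sum_{v'\sim v}(w_{vv'}-w_{v'v})]$. With $\Phi=p(v)u(v)$, this yields
\begin{equation}\label{eq_green}
\E\big[p(v)Gu(v)-u(v)G^*p(v)\big]=\sum_{v'\sim v}J_{vv'}(p,u),
\end{equation}
where
\[
J_{vv'}(p,u)=\E\big[w_{vv'}\,p(v)u(v')-w_{v'v}\,p(v')u(v)\big]=-J_{v'v}(p,u).
\]
Let $\En_W(f)$ be the sum of $\E(f(v')-f(v))^2$ over the edges meeting a set $W$, and let $\En(f)$ be the sum over all edges. If $f$ vanishes outside a finite set $D$, then \eqref{eq_green} applied to $(1,f^2)$ and summed over $D$ gives
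\begin{equation}\label{eq_energy}
-2\sum_{v\in D}\E[f(v)Gf(v)]=\sum_{\{v,v'\}}\E\big[(w_{vv'}+w_{v'v})(f(v')-f(v))^2\big]\geq c\,\En(f).
\end{equation}
The same holds for $G^*$.

For $D$ finite with exit time $\tau$, and $g$ bounded, define
\[
U_\lambda g(v,h)=\E_{v,h}\int_0^\tau\lambda e^{-\lambda t}g(X_t,h_t)\,dt.
\]
Decomposing at the first jump shows that $u=U_\lambda g$ has the regularity required above and solves $\lambda u-Gu=\lambda g$ on $D$. It vanishes outside $D$. We define $U_\lambda^*$ from $G^*$ in the same way. Summing \eqref{eq_green} over $D$ gives
\begin{equation}\label{eq_duality}
\sum_{v\in D}\E[f\,U_\lambda g](v)=\sum_{v\in D}\E[g\,U^*_\lambda f](v).
\end{equation}

\begin{lemma}\label{lem_invariance}
Start the walk at a fixed vertex with the Gibbs measure as initial law. The walk does not explode. At each time, the law of the position and the profile, seen modulo the translations of the graph, is bounded by the product of the Gibbs measure and the counting measure on one period. On a cell, the same holds with the counting measure on the cell, and almost surely every local time tends to infinity.
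\end{lemma}

\begin{proof}
Taking $f=1$ in \eqref{eq_duality} shows that the product of the counting and Gibbs measures is sub-invariant for all $U_\lambda$, hence for the killed semigroup. Let $D$ increase to the whole graph and sum over the translates of the starting point. This gives the bound, for the process killed at explosion. The expected number of jumps in a bounded time is then finite, so there is no explosion. On a cell, if some local time stayed bounded, some gradient would tend to infinity. The bound on the law of the profile excludes this.
\end{proof}

A gradient changes only while the walker is on the edge, and then at unit speed. Lemma \ref{lem_invariance} therefore has the following consequence under $\tilde\PP^\rho_v$. Outside an event of negligible probability,
\begin{equation}\label{eq_gradients}
\text{all gradients within $n^2$ columns of $v$ stay in $[-L-1,L+1]$ up to time $n^2$.}
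\end{equation}

\section{A local Poincar\'e inequality}\label{sec_poincare}

The energy $\En_W(f)$ measures only the dependence of $f$ on the position of the walker. If $f$ solves the equation, it also controls the dependence on the nearby heights.

\begin{lemma}\label{lem_poincare}
Let $W$ be a set of $m\leq2kM$ vertices of $\Gamma$, of $\tilde\Gamma$ or of a cell. Assume that the edges meeting $W$ include at most one bridge and form a connected graph, with vertex set $\overline W\neq W$. Let $|f|\leq1$, and assume that $|Gf|\leq\lambda$ on $W$ or that $|G^*f|\leq\lambda$ on $W$. Fix $v_0\in W$ and let $\bar f=\E[f(v_0)\mid h(v),\,v\notin W]$. Then
\[
\sum_{v\in\overline W}\E\big(f(v)-\bar f\,\big)^2\leq(m\Theta)^C\big(\En_W(f)+\lambda^2\big)+\epsilon_n.
\]
\end{lemma}

\begin{proof}
Write $\Delta=\En_W(f)+\lambda^2$. Summing along a path gives
\begin{equation}\label{eq_path}
\E(f(v)-f(v'))^2\leq Cm\Delta\qquad\text{for }v,v'\in\overline W.
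\end{equation}
So it suffices to treat $v=v_0$.

Let $A$ be the event that all edges meeting $W$ are good, and let $\eta=c/(m\Theta)$ with $c$ small. Let $h\in A$ and $y\in[-\eta,\eta]^W$. At the profile $h+y$, the rates on these edges are at most $\Theta$, and the Gibbs weight is within a factor $2$ of its value at $h$. At such a profile the assumption on $f$ gives
\[
|\partial_vf(v)|\leq\lambda+\Theta\sum_{v'\sim v}|f(v')-f(v)|\qquad\text{for }v\in W.
\]
Hence, if two points $y,y'$ of the cube differ only in the coordinate $v$,
\[
\E\big[\one_A\big(f(v,h+y')-f(v,h+y)\big)^2\big]\leq C\Theta^2\Delta.
\]
By \eqref{eq_path} and the comparison of weights, we may replace the walker's position $v$ by $v_0$ at the cost of $Cm\Delta$. Changing the $m$ coordinates in turn, and bounding $f$ by $1$ outside $A$, we get
\begin{equation}\label{eq_translation}
\sup_{y\in[-\eta,\eta]^W}\E\big(f(v_0,h+y)-f(v_0,h)\big)^2\leq Cm^3\Theta^2\Delta+\epsilon_n.
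\end{equation}

Let $f_\eta$ be the convolution of $f(v_0,\cdot)$ with a smooth product probability density at scale $\eta$, supported in the cube. Then $\E(f_\eta-f(v_0))^2$ and each $\eta^2\E(\partial_vf_\eta)^2$, $v\in W$, are at most a constant times the left side of \eqref{eq_translation}.

It remains to apply a Poincar\'e inequality to $f_\eta$, conditionally on the heights outside $W$. Suppose first that $\gamma$ is replaced by $g_L$. For $y$ supported in $W$, we have $\sum_vy(v)^2\leq Cm^2\sum_{\{v,v'\}}(y(v)-y(v'))^2$. By \eqref{eq_rates}, the conditional law is therefore uniformly log-concave with modulus at least $c/(m^2L)$. Its Poincar\'e constant is at most $Cm^2L$ by \cite{BL}. Restoring $\gamma$ multiplies the constant by at most $4$, by the bounded perturbation principle \cite{HS}.
\end{proof}

\section{Comparison of the two walks}\label{sec_comparison}

In this section we prove Proposition \ref{prop_comparison}. Let $D$ be the set of vertices in the columns $[-an,an]$. Let $U_i^*$ and $\tilde U_i$ be the resolvents killed outside $D$, with parameter $\lambda_i/t_n$, for the adjoint walk on $\Gamma$ and for the cut walk respectively. We regard $\varphi_i$ as the function $v\mapsto\varphi_i(x(v)/n)$.

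Let $p_0(v,h)$ be $\one_{\{v\in D\cap(\Z\times\{i_0\})\}}\varphi_0(v)$ times $\rho$ evaluated at the profile translated by $-x(v)$. Define
\[
p_i=\varphi_i\,U_i^*p_{i-1},\qquad u_{m+1}=1,\qquad u_i=\tilde U_i(\varphi_iu_{i+1})\qquad(1\leq i\leq m).
\]
Dividing by constants, we assume that all these functions are bounded by $1$.

\subsection{Choice of the windows}
The functions $U_i^*p_{i-1}$ do not depend on the offset. By \eqref{eq_energy} and the resolvent equation,
\begin{equation}\label{eq_total}
\En(U_i^*p_{i-1})\leq Cn/t_n,\qquad\En(u_i)\leq Cn/t_n.
\end{equation}
Let $W_j$ and $\tilde W_j$ be the vertex sets of the $j$-th window in $\Gamma$ and in $\tilde\Gamma$. Each edge meets a window for only $O(L)$ of the $M$ offsets. We can therefore choose the offset so that both ends of $D$ are central and, for all $i\leq m$,
\begin{equation}\label{eq_pigeon}
\sum_j\En_{W_j}(U_i^*p_{i-1})\leq C\,\frac LM\,\frac n{t_n}.
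\end{equation}

\subsection{A coupling of the profiles}
Fix an interval $I$ of $O(n)$ columns with central endpoints, containing all the columns on which the functions above depend. The \emph{common part} of a profile is its restriction to the columns of $I$ not strictly inside a window.

Sample $h$ from $\mu$. Let $\tilde h$ have the same common part, and complete it inside the windows according to the conditional law under $\tilde\mu$. Call $\nu$ the law of $(h,\tilde h)$. By Lemma \ref{lem_gibbs}, the law of $\tilde h$ is at negligible distance from $\tilde\mu$ on $I$. Given the common part, the interiors of the windows in $h$ and $\tilde h$ are all independent. The law of each depends only on the two columns bounding that window.

Let $O$ be the set of vertices of $D$ lying in no window. For $p$ defined on $\Gamma$ and $u$ defined on $\tilde\Gamma$, set
\[
\langle p,u\rangle=\sum_{v\in O}\E_\nu\big[p(v,h)\,u(v,\tilde h)\big].
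\]
Only $o(n)$ vertices of $D$ are not central. By \eqref{eq_duality} and Lemma \ref{lem_gibbs}, the two sums to be compared in Proposition \ref{prop_comparison} are $\langle p_m,u_{m+1}\rangle+o(n)$ and $\langle p_0,u_1\rangle+o(n)$. It is thus enough to prove, for each $i$, that
\begin{equation}\label{eq_step}
\langle p_{i-1},u_i\rangle-\langle p_i,u_{i+1}\rangle=o(n).
\end{equation}

\subsection{The currents entering the windows}
Fix $i$, and write $\lambda=\lambda_i/t_n$, $p=U_i^*p_{i-1}$ and $u=u_i$. At a vertex $v\in O$ the two generators coincide. Moreover, under $\nu$ the conditional law of $h(v)=\tilde h(v)$ given all other heights is the Gibbs one. So \eqref{eq_green} holds at $v$ under $\nu$. We sum it over $O$ and use the two resolvent equations. Edges inside $O$ cancel, and edges leaving $D$ contribute nothing. We obtain
\begin{equation}\label{eq_currents}
\lambda\big(\langle p_{i-1},u_i\rangle-\langle p_i,u_{i+1}\rangle\big)=\sum_jJ_j(p,u),\qquad J_j(p,u)=\sum_{v\in O,\ v'\in W_j,\ v\sim v'}J_{vv'}(p,u).
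\end{equation}
Here $j$ runs over the $O(n/M)$ windows in $D$, and expectations are taken under $\nu$. The edges in $J_j$ belong to both graphs, and their rates depend only on the common part.

Fix $j$. Let $\bar p$ and $\bar u$ be the averages of Lemma \ref{lem_poincare} for $W_j$ and $\tilde W_j$, viewed as functions which do not depend on the position of the walker. By bilinearity,
\[
J_j(p,u)=J_j(p-\bar p,u-\bar u)+J_j(p,\bar u)+J_j(\bar p,u)-J_j(\bar p,\bar u).
\]

In $J_j(p,\bar u)$ we may replace $\bar u$ by $u'=\E_\nu[\bar u\mid h]$. By the conditional independence noted above, $u'$ does not depend on the heights in $W_j$. Thus $Gu'=0$ on $W_j$. Summing \eqref{eq_green} over $W_j$, in the original graph, gives
\[
|J_j(p,\bar u)|=\Big|\sum_{v\in W_j}\E\big[u'\,G^*p(v)\big]\Big|\leq C\lambda L.
\]
In $J_j(\bar p,u)$ we replace $\bar p$ by $\E_\nu[\bar p\mid\tilde h]$, which does not depend on the heights in $\tilde W_j$. We then replace the law of $\tilde h$ by $\tilde\mu$. This has a negligible cost, since the integrand involves only bounded functions and square integrable rates. Summing \eqref{eq_green} over $\tilde W_j$, in the cut graph, gives $|J_j(\bar p,u)|\leq C\lambda L+\epsilon_n$. The same argument gives $|J_j(\bar p,\bar u)|\leq\epsilon_n$.

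For the remaining term we bound the rates by $\Theta$ outside a negligible event. The Cauchy--Schwarz inequality and Lemma \ref{lem_poincare} give
\[
|J_j(p-\bar p,u-\bar u)|\leq\Theta^C\big(\En_{W_j}(p)+\lambda^2\big)^{1/2}\big(\En_{\tilde W_j}(u)+\lambda^2\big)^{1/2}+\epsilon_n.
\]
We sum over $j$, using \eqref{eq_pigeon} for $p$ and \eqref{eq_total} for $u$. Since $\lambda\leq L/M$, this yields
\[
\sum_j|J_j(p,u)|\leq C\lambda n\Big(\Theta^C(L/M)^{1/2}+L/M\Big)+\epsilon_n=o(\lambda n).
\]
With \eqref{eq_currents}, this proves \eqref{eq_step}, hence Proposition \ref{prop_comparison}.

\section{The local times of the cut walk}\label{sec_lines}

\subsection{A single cell}
Let $a$ be either end of a cell, and let $a'$ be the other end. Run the walk on this cell from $a$, with the Gibbs measure as initial law. Let $Y_s$ be its profile at time $\inf\{t:\ell_t(a)>s\}$, which is finite by Lemma \ref{lem_invariance}. Set $Q(s)=Y_s(a')-Y_s(a)$. The function $s\mapsto s+Q(s)$ is non-decreasing, since it is the height of $a'$ up to a constant.

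\begin{lemma}\label{lem_cell}
The process $Q$ is stationary and centered, and $\E Q(0)^2\sim\sigma^2M$. There is $B=n^{o(1)}$ such that:
\begin{enumerate}
\item[(i)] $\E[Q(0)^2;|Q(0)|>B/2]$ is negligible;
\item[(ii)] $|\E[Q(0)Q(s)]|\leq e^{-s/B}\,\E Q(0)^2+\epsilon_n$ for all $s\geq0$;
\item[(iii)] $\PP(s+Q(s)=Q(0))\geq1/2$ for $0\leq s\leq1/B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma \ref{lem_gibbs} gives the mean and the variance of $Q(0)$, as well as (i) if $B\geq2M^2$. Except on a negligible event, the total jump rate at $a$ is at most $C\Theta$ during the first unit of time. The height of $a'$ does not change before the first jump, which gives (iii) if $B\geq\Theta^2$.

For a function $g$ of the profile with $|g|\leq1$, and $\lambda>0$, let
\[
u(v,h)=\E_{v,h}\int_0^\infty\lambda e^{-\lambda\ell_t(a)}g(h_t)\,d\ell_t(a).
\]
Then $Gu=0$ away from $a$, and $Gu(a)=\lambda(u(a)-g)$. Moreover $u(a)=V_\lambda g$, where $V_\lambda$ is the normalized resolvent of the Markov process $Y$. Summing \eqref{eq_green} with $p=1$ gives $\E V_\lambda g=\E g$. Hence $Y$ is stationary.

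Now let $g$ be centered, and write $\|\cdot\|$ for the $L^2$ norm. We apply Lemma \ref{lem_poincare} to the cell minus $a$, and then \eqref{eq_energy}. For a suitable $B=n^{o(1)}$, independent of $\lambda$ and $g$,
\[
\|V_\lambda g\|^2-\epsilon_n\leq B\lambda\,\E\big[V_\lambda g\,(g-V_\lambda g)\big]\leq\frac{B\lambda}2\big(\|g\|^2-\|V_\lambda g\|^2\big).
\]
Equivalently, $\|V_\lambda g\|^2-\epsilon_n\leq(1+\frac2{B\lambda})^{-1}(\|g\|^2-\epsilon_n)$. Iterating $m$ times with $\lambda=m/s$ gives
\[
\limsup_{m\to\infty}\|V_{m/s}^mg\|^2\leq e^{-2s/B}\|g\|^2+\epsilon_n.
\]
Take for $g$ the height difference between $a'$ and $a$, truncated at $\pm B$ and divided by $B$. It is centered by symmetry. The process $s+Q(s)$ is monotone with continuous mean, hence continuous in probability. Therefore $\E[g\,V^m_{m/s}g]\to\E[g(Y_0)g(Y_s)]$. This and (i) prove (ii).
\end{proof}

\subsection{The Ray--Knight lines}
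We number the cells so that the walk starts between $a_0$ and $a_1$, and normalize the initial height of the starting vertex to $0$. The density $\rho$ involves only the starting cell.

Attach to each oriented edge $(v,v')$ an independent Poisson process of unit intensity on $(0,\infty)^2$. The walker at $v$, with local time $s$ there, jumps to $v'$ if this process has a point $(s,y)$ with $y\leq w_{vv'}$. An excursion out of a cell begins and ends at the same vertex, and leaves the heights in the cell unchanged. So the walk observed while it is in a cell is the walk on that cell, driven by the initial gradients and the Poisson processes of that cell. These processes are independent for different cells.

For $j\geq2$, the cell between $a_{j-1}$ and $a_j$ is entered at $a_{j-1}$. Let $Q_j$ be its process from Lemma \ref{lem_cell}, extended to a stationary process on $\R$. The \emph{line} started at height $y_i$ from $a_i$, $i\geq1$, is the sequence
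\[
y_j=y_{j-1}+Q_j\big(y_{j-1}-h_0(a_{j-1})\big),\qquad j>i.
\]
Lines do not cross, and they stay together once they meet. The initial profile $(h_0(a_j))_{j\geq1}$ is a line. Lines started from $a_i$, $i\leq0$, are defined in the same way and run to the left. They are independent of the right lines, given the starting cell.

Consider the time at which the height of $a_i$ first exceeds $y_i$, which is $0$ if $y_i<h_0(a_i)$. Almost surely,
\begin{equation}\label{eq_order}
\text{the heights of the $a_j$ lie weakly below the line before this time, and weakly above it afterwards.}
\end{equation}
This follows by induction over the cells, from the monotonicity of $s+Q_j(s)$. Indeed, if this time is positive and finite, each subsequent cell has then been run up to a local time determined by the previous cells. Almost surely it has no excursion at exactly that local time, so the heights equal the line.

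\begin{lemma}\label{lem_absorption}
For $n$ large, any two lines running in the same direction almost surely meet. Let $a,\eta>0$ be fixed. If two lines start from the same vertex at distance at most $\eta\sqrt n$, the probability that they have not met after $\lfloor an/M\rfloor$ cells is at most $C\eta^{1/2}a^{-1/4}+o(1)$, with $C$ independent of $a$ and $\eta$.
\end{lemma}

\begin{proof}
The gap is a non-negative martingale and a Markov chain. From $d$ it jumps to a variable distributed as $d'=d+Q(d)-Q(0)$. Since $\E d'=d$,
\[
\sqrt d-\E\sqrt{d'}=\frac{\E(\sqrt{d'}-\sqrt d)^2}{2\sqrt d}\geq\frac{\E[(d'-d)^2;|d'-d|\leq B]}{8\sqrt d\,(d+B)}.
\]
For $d\geq1/B$, Lemma \ref{lem_cell} bounds the last numerator from below by $cM\min(1,d/B)$. For $0<d<1/B$, it gives $\PP(d'=0)\geq1/2$. So the function $\Psi(d)=\sqrt d+\one_{\{d>0\}}$ satisfies
\[
\E\Psi(d')\leq\Psi(d)-cM(an)^{-3/4}\qquad\text{for }0<d\leq\sqrt{an}
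\]
when $n$ is large. The expected exit time from $(0,\sqrt{an}]$ is thus at most $C(\eta^{1/2}n^{1/4}+1)(an)^{3/4}/M$. The exit occurs at the top with probability at most $\eta/\sqrt a$. Markov's inequality gives the second claim.

For fixed $n$, the same estimates bound the expected decrease of $\Psi$ from below on every bounded interval $(0,d_0]$. A non-negative martingale is almost surely bounded, so the gap reaches $0$.
\end{proof}

In particular, by \eqref{eq_order}, the walk stays in a finite set as long as the heights of $a_0$ and $a_1$ stay bounded. A cell in which the walk spends infinite time has infinite local time at both ends. It follows that all heights tend to infinity almost surely.

For $x\neq0$, let $a(x)$ be the vertex $a_j$ closest to the column $x(\tilde X_0)+nx$. A point $q=(x,y)$ of the plane defines an \emph{outward line}: it starts from $a(x)$ at height $y\sigma\sqrt n$ and runs away from the starting cell. If $x=0$, we use two lines, started from $a_0$ and $a_1$. We rescale lines by dividing columns by $n$ and heights by $\sigma\sqrt n$.

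\begin{lemma}\label{lem_lines}
The rescaled outward lines from the rational points, together with the initial profile, converge in distribution locally uniformly. The limit consists of two independent families of coalescing standard Brownian motions, one running to the right and one to the left. The initial profile converges to the pair of lines from $(0,0)$.
\end{lemma}

\begin{proof}
Consider finitely many right lines. They are martingales for the filtration which reveals the cells one by one. By Lemma \ref{lem_cell}, their increments have conditional variance $\sigma^2M(1+o(1))$ and satisfy Lindeberg's condition. The conditional covariance of two increments is $o(M)$ whenever the lines are at distance at least $\delta\sqrt n$, for any fixed $\delta>0$.

The family is therefore tight. In any limit, the lines are standard Brownian motions and martingales for their joint filtration, and two of them have no covariation while they are apart. The difference of two lines is a continuous martingale of constant sign, so it stays at $0$ once it gets there. These properties characterize coalescing Brownian motions. The left lines are treated in the same way, and $h_0(a_0)$ and $h_0(a_1)$ are $o(\sqrt n)$ in probability.
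\end{proof}

\section{Convergence of the cut walk}\label{sec_conv}

We recall the construction of $\X$ from \cite[Sections 2--4 and 10]{TW} and \cite[Section 2]{Dumaz}. Detailed proofs for a Brownian initial profile are given in \cite{Mareche}.

The Brownian web provides a continuous curve $\Lambda_z:\R\to\R$ through each point $z=(x,y)$ of the plane. Its part to the right of $x$ is the forward line of $z$, and its part to the left is the backward line. The forward lines of countably many fixed points are coalescing standard Brownian motions. So are the backward lines, read from right to left. No two curves cross, and the parts of the web in the half-planes $\{x\leq0\}$ and $\{x\geq0\}$ are independent.

Let $b=\Lambda_{(0,0)}$. For $z$ above $b$, the function $\Lambda_z-b$ has compact support, and we set $T(z)=\int(\Lambda_z-b)$. The times $T(z)$, for rational $z$ above $b$ with non-zero abscissa, are dense in $[0,\infty)$. The motion $\X$ is the continuous process such that, for these $z=(x,y)$ and all bounded continuous $\varphi$,
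\begin{equation}\label{eq_tsrm}
\X_{T(z)}=x,\qquad\int_0^{T(z)}\varphi(\X_s)\,ds=\int\varphi\,(\Lambda_z-b).
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop_cut}]
By Lemma \ref{lem_lines} and the Skorohod representation theorem, we may assume that the rescaled rational outward lines converge almost surely to the outward lines of a Brownian web. The rescaled initial profile $b^n$ then converges to $b$.

Fix a rational $z=(x,y)$ with $x\neq0$, and work on the event that $z$ is above $b$. Let $T^n(z)$ be the time at which the height of $a(x)$ first exceeds $y\sigma\sqrt n$. Let $\Lambda^n_z(x')$ be the height of $a(x')$ at that time, divided by $\sigma\sqrt n$.

\emph{A priori bounds.} For $y_*$ a positive integer, let $T_*$ be the first time at which $a_0$ or $a_1$ has height larger than $y_*\sigma\sqrt n$. Before $T_*$, the profile lies below the two lines from $(0,y_*)$, by \eqref{eq_order}. By Lemma \ref{lem_absorption}, these lines meet the initial profile within $An$ columns, with probability close to $1$ if $A$ is large. On this event the walk stays within $An$ columns until $T_*$.

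By \eqref{eq_gradients}, the heights within a cell differ by $n^{o(1)}$ up to time $n^2$. The sum of the local times at time $\min(T_*,n^2)$ is therefore $O(n^{3/2})$ in probability. Hence $T_*=O(n^{3/2})$ in probability, and \eqref{eq_gradients} holds up to $T_*$. At time $T_*$, both $a_0$ and $a_1$ have height $(y_*-o(1))\sigma\sqrt n$. So if $y_*$ is large, $T^n(z)\leq T_*$ with probability close to $1$.

\emph{Convergence of the profile.} Fix $x'\notin\{0,x\}$. We claim that $\Lambda^n_z(x')\to\Lambda_z(x')$ in probability. Let $y'$ be rational, and suppose that $z'=(x',y')$ lies strictly above $\Lambda_z$. Since curves do not cross and their marginals have no atoms, almost surely $z$ lies strictly below $\Lambda_{z'}$.

Suppose first that $x$ and $x'$ have the same sign, and let $x_*$ be the one closer to $0$. Choose a rational outward line, started between $0$ and $x_*$, which passes strictly between $\Lambda_z$ and $\Lambda_{z'}$ at $x_*$. Almost surely it passes strictly above $z$ and strictly below $z'$, and so does the corresponding discrete line for $n$ large. At time $T^n(z)$ the profile is below this discrete line at $a(x)$. By \eqref{eq_order} it is also below it at $a(x')$, so $\Lambda_z^n(x')<y'$.

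Suppose now that $x$ and $x'$ have opposite signs. The values $\Lambda_z(0)$ and $\Lambda_{z'}(0)$ are independent Gaussian variables, so they are distinct. Choose rationals $\Lambda_z(0)<y_1<y_2<\Lambda_{z'}(0)$. The outward line from $(0,y_1)$ passes strictly above $z$, and the one from $(0,y_2)$ passes strictly below $z'$. At time $T^n(z)$, the end of the starting cell on the side of $x$ has rescaled height at most $y_1$, by \eqref{eq_order}. The other end has rescaled height at most $y_1+o(1)<y_2$, by \eqref{eq_gradients}. A second use of \eqref{eq_order} gives $\Lambda^n_z(x')<y'$.

Reversing the inequalities treats the case where $z'$ lies below $\Lambda_z$. This proves the claim.

\emph{Proof of (i).} A cell has $kM(1+o(1))$ vertices. By \eqref{eq_gradients}, each of their local times differs by $n^{o(1)}$ from the local time at an end of the cell. With the a priori bounds, this gives, for bounded continuous $\varphi$,
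\[
\int_0^{T^n(z)/t_n}\varphi(\tilde\xi^n(s))\,ds=\int\varphi\,(\Lambda^n_z-b^n)+o(1)
\]
in probability. The a priori bounds also control the support and the supremum of $\Lambda_z^n-b^n$. By the claim and Fubini's theorem, the right side converges in probability to $\int\varphi\,(\Lambda_z-b)$. The choice $\varphi=1$ gives $T^n(z)/t_n\to T(z)$.

The functions $t\mapsto\int_0^t\varphi(\tilde\xi^n(s))\,ds$ are uniformly Lipschitz, and the times $T(z)$ are dense. By \eqref{eq_tsrm}, these functions converge locally uniformly in probability to $t\mapsto\int_0^t\varphi(\X_s)\,ds$. This proves (i).

\emph{Proof of (ii).} Choose a rational $x\in(a,2a)$, and let $\eta>0$. Consider the line started from $a(x)$ at distance $\eta\sigma\sqrt n$ above the initial profile. By Lemma \ref{lem_absorption}, it meets the initial profile before the abscissa $2a$, except with probability $C\eta^{1/2}+o(1)$. On this event, \eqref{eq_order} shows that $\tilde\xi^n$ cannot reach $2a$ before the local time at $a(x)$ reaches $\eta\sigma\sqrt n$.

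Take a rational $y\in(b(x),b(x)+\eta)$ and let $z=(x,y)$. For $n$ large, the hitting time of $2a$ by $\tilde\xi^n$ is then at least $T^n(z)/t_n$. This converges in probability to $T(z)$, which is at least $\tau_a$ by \eqref{eq_tsrm}. The same argument applies to $-2a$. Letting $\eta\to0$ proves (ii).
\end{proof}

\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{lem_gibbs}]
\emph{The transfer operator.} Describe column $x$ by its shape $\omega=(h(x,i)-h(x,o))_{i\neq o}$, and let $q=h(x+1,o)-h(x,o)$. Let $\mathsf e(\omega)$ be the square root of the Gibbs weight of the edges inside a column. Let $K(\omega,q,\omega')$ be a constant times $\mathsf e(\omega)\mathsf e(\omega')$ times the weight of the edges between two consecutive columns. Since $R(u)\geq c_wu^2/2$ and the columns are connected,
\begin{equation}\label{eq_kernel}
0<K(\omega,q,\omega')\leq C\exp\big(-c(|\omega|^2+q^2+|\omega'|^2)\big).
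\end{equation}
The operators $K_\theta$ on $L^2(d\omega)$ with kernels $\int e^{i\theta q}K\,dq$ are Hilbert--Schmidt, and depend analytically on $\theta\in\mathbb C$.

Choose the constant so that $K_0$ has spectral radius $1$. By Jentzsch's theorem, $1$ is a simple eigenvalue with positive right and left eigenfunctions $\psi$ and $\psi'$, and the rest of the spectrum lies in a smaller disk. For real $\theta\neq0$, the kernel of $K_\theta$ is strictly smaller in modulus than that of $K_0$. Pairing an eigenvalue equation with $\psi'$ shows that $K_\theta$ has spectral radius less than $1$. Moreover $\|K_\theta\|_{HS}$ tends to $0$ at infinity on $\R$, and is square integrable there. For $\theta_0$ small, analytic perturbation theory therefore gives
\begin{equation}\label{eq_spectral}
K_\theta^m=\kappa(\theta)^mP_\theta+O(e^{-cm})\quad(\theta\in\mathbb C,\ |\theta|\leq2\theta_0),\qquad\|K_\theta^m\|\leq Ce^{-cm}\quad(\theta\in\R,\ |\theta|\geq\theta_0).
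\end{equation}
Here $\kappa$ is analytic and $P_\theta$ is an analytic projection of rank one. Set $\pi(\theta)=\int\mathsf e\,P_\theta\mathsf e$. Then $\pi(0)>0$, and we may assume that $\pi$ does not vanish for $|\theta|\leq2\theta_0$. By the symmetry $h\mapsto-h$, the functions $\kappa$ and $\pi$ are even, and real on the real axis. We define $\sigma^2$ by $\ln\kappa(\theta)=-\sigma^2\theta^2/2+O(\theta^4)$.

\emph{Proof of (i).} The free measure on an interval has a density proportional to $\mathsf eK\cdots K\mathsf e$. By \eqref{eq_spectral} it converges to the stationary Markov chain $\mu$ with densities proportional to $\psi'K\cdots K\psi$. Under all these measures, the density of two consecutive columns is $K$ times two functions of the shapes which are bounded in $L^2$. With \eqref{eq_kernel}, this gives the Gaussian tails. The characteristic function of $h(m,o)-h(0,o)$ is proportional to $\int\psi'K_\theta^m\psi$ or to $\int\mathsf eK_\theta^m\mathsf e$. So this variable is centered, with variance $\sigma^2m+O(1)$.

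To see that $\sigma^2>0$, let $Z_x$ be the sum of $r(h(v')-h(v))$ over the edges from a vertex $v$ in column $x$ to a vertex $v'$ in column $x+1$. Integrate by parts under $\mu$ in the variable $q$ between these two columns. This shows that the $Z_x$ are orthogonal, and that $\E[Z_x(h(m,o)-h(0,o))]=1$ for $0\leq x<m$. Bessel's inequality gives $\sigma^2\geq1/\E Z_0^2>0$.

\emph{Construction of $\gamma$.} Define the real even function
\[
\gamma_0(q)=\frac1{2\pi}\int_{-\theta_0}^{\theta_0}e^{-i\theta q}\,\kappa(\theta)^L\,\frac{\pi(0)}{\pi(\theta)}\,d\theta,
\]
where the $\pi$ in the prefactor is the usual constant. For $q\geq0$, move the path of integration to $\operatorname{Im}\theta=-y$ with $0\leq y\leq CL^{-1/3}$. The two vertical segments contribute $O(e^{-cL}/(1+q))$. For $\theta=t-iy$, the exponential factors in the integrand equal
\[
\exp\Big(-yq+\tfrac12\sigma^2Ly^2-\tfrac12\sigma^2Lt^2+it(\sigma^2Ly-q)+O(Lt^4)+o(1)\Big).
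\]
For $q\leq L^{2/3}$ we take $y=q/(\sigma^2L)$. This gives $\gamma_0=(1+o(1))g_L$ and $|\gamma_0'|\leq Cg_L$, uniformly in this range. For $q\geq L^{2/3}/2$ we take $y=L^{-1/3}/(2\sigma^2)$, which gives $|\gamma_0(q)|\leq Ce^{-yq/2}+Ce^{-cL}/q$. Since $L^{1/3}\geq(\ln n)^{4/3}$, the $L^2$ norm of $\gamma_0$ on $\{|q|\geq L^{2/3}/2\}$ is negligible.

Let $\chi$ be a smooth even cutoff with $|\chi'|\leq1$, equal to $1$ for $|q|\leq L^{2/3}/2$ and to $0$ for $|q|\geq L^{2/3}$. Then $\gamma=\chi\gamma_0+(1-\chi)g_L$ has the stated bounds, and $\|\gamma-\gamma_0\|_2$ is negligible.

\emph{Comparison of the measures.} Integrate out the interior of a window. This leaves a kernel in the two boundary shapes and the total height difference $q$. Call it $N$ for $\mu$ and $\tilde N$ for $\tilde\mu$. With a suitable normalization, their Fourier transforms in $q$ are
\[
N_\theta=K_\theta^{3L},\qquad\tilde N_\theta=\frac{\hat\gamma(\theta)}{\pi(0)}\,K_\theta^L\,(\mathsf e\otimes\mathsf e)\,K_\theta^L.
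\]
Since $P_\theta$ has rank one, $P_\theta(\mathsf e\otimes\mathsf e)P_\theta=\pi(\theta)P_\theta$. So \eqref{eq_spectral} and the definition of $\gamma_0$ give, for real $|\theta|\leq\theta_0$,
\[
\|N_\theta-\tilde N_\theta\|_{HS}\leq Ce^{-cL}+C|\hat\gamma(\theta)-\hat\gamma_0(\theta)|.
\]
For real $|\theta|\geq\theta_0$, both kernels have Hilbert--Schmidt norm at most $Ce^{-cL}\|K_\theta\|_{HS}$. By Plancherel's theorem, $\int\|N(q)-\tilde N(q)\|_{HS}^2\,dq$ is negligible. Also $\int e^{|q|}(\|N(q)\|_{HS}+\|\tilde N(q)\|_{HS})\,dq\leq e^{CL}$, by \eqref{eq_kernel} and the bound on $\gamma$. Splitting at $|q|=L^2$, we conclude that
\[
\int\|N(q)-\tilde N(q)\|_{HS}\,dq\quad\text{is negligible.}
\]

Under $\mu$, the density of the restricted profile is a product of kernels $K$ and $N$, with boundary factors $\psi'$ and $\psi$. Under $\tilde\mu$, it is proportional to the same product with $\tilde N$ in place of $N$, and with boundary factors $\mathsf eK_0^m$ and $K_0^{m'}\mathsf e$, where $m,m'\geq L$. These factors are within $Ce^{-cL}$ of fixed positive multiples of $\psi'$ and $\psi$.

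Replace the differing factors one at a time. There are at most $n^2$ of them. The products of the remaining integrated kernels stay bounded, because the powers of $K_0$ are bounded and $\tilde N_0-K_0^{3L}$ is negligible. Each replacement therefore changes the density by a negligible amount in $L^1$. This proves (ii).
\end{proof}

\end{document}
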